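\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\tcal}{\mathcal{T}}
\newcommand{\ncal}{\mathcal{N}}
\newcommand{\dcal}{\mathcal{D}}
\newcommand{\jcal}{\mathcal{J}}
\newcommand{\kcal}{\mathcal{K}}
\newcommand{\ca}{\mathfrak{a}}
\newcommand{\cb}{\mathfrak{b}}
\newcommand{\mar}{\mathfrak{m}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}
\newtheorem{defn}[theo]{{\sc Definition}}
\newenvironment{rem}{\medskip\noindent{\it Remark:\/} }{\medskip}
\numberwithin{equation}{section}

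\title[Near-Ramanujan bounds]{Near-Ramanujan bounds for deformations of Fuchsian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma\subset PSL_2(\R)$ be a torsion-free lattice with cusps, and let $\lambda_f(n)$ be the normalized Fourier coefficients of a cusp form or unitary Eisenstein series $f$ for $\Gamma$. Sarnak suggested that the Ramanujan--Petersson bound $\lambda_f(n)=O(|n|^{\epsilon})$ may hold even when $\Gamma$ is not arithmetic. The exponent known for cusp forms on general lattices is $1/3$. We prove that
$$\lambda_f(n)=O(|n|^{\theta}),\qquad \theta=C_0\,\frac{\log R}{R},$$
for all such $f$ and almost every $\Gamma$ whose Margulis constant is at least $R$. Here $R$ is large and $C_0$ is an absolute constant. In particular, on a Weil--Petersson random surface of large genus with a fixed number of cusps, the Ramanujan--Petersson bound holds up to an exponent that tends to zero. For almost every lattice as above, we also bound the Hecke $L$-functions of holomorphic cusp forms by $|t|^{1/6+3\theta}$ on the critical line. The proof rests on a decoupling inequality over Teichm\"uller space.
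\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $\Gamma\subset PSL_2(\R)$ be a lattice acting on the upper half-plane $\HH$, with a cusp at $\infty$ whose stabilizer is generated by $z\mapsto z+1$. Put $e(x)=e^{2\pi i x}$. A holomorphic cusp form of even weight $k$ has an expansion
$$f(z)=\sum_{n\geq 1}\lambda_f(n)\,n^{\frac{k-1}{2}}e(nz),$$
and we set $\lambda_f(n)=0$ for $n<0$. A Maass cusp form, a residual eigenfunction or an Eisenstein series with $\Re s=1/2$ has an expansion
$$f(x+iy)=f_0(y)+\sum_{n\neq0}\lambda_f(n)\,y^{1/2}K_{s-1/2}(2\pi|n|y)\,e(nx),$$
where $s(1-s)$ is the eigenvalue and $f_0(y)=O(y^{1/2})$ as $y\to\infty$; see \cite{Iw}. In this paper a \emph{form} is a function of one of these kinds. The Ramanujan--Petersson bound is the estimate $\lambda_f(n)=O_\epsilon(|n|^\epsilon)$ for every $\epsilon>0$. Hecke's elementary argument gives the exponent $1/2$.

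For congruence groups, the Ramanujan--Petersson bound for holomorphic cusp forms is Deligne's theorem \cite{De}, and Kim and Sarnak \cite{KS} obtained the exponent $7/64+\epsilon$ for Maass cusp forms. Selberg \cite{Se} obtained $3/10$ for holomorphic cusp forms on any subgroup of finite index in the modular group.

Only countably many conjugacy classes of lattices are arithmetic, and much less is known about the others. Good \cite{G1} reached the exponent $1/3$ for holomorphic cusp forms of weight $k>2$ on an arbitrary lattice. For Maass cusp forms, work of Sarnak \cite{Sa} and Petridis \cite{Pe} broke Hecke's bound, and Bernstein and Reznikov \cite{BR} then proved the exponent $1/3+\epsilon$. Edwards \cite{Ed} obtained a power saving for Eisenstein series. Sarnak suggested that the Ramanujan--Petersson bound might hold for all lattices (see \cite[\S0.7]{BR}), but we know of no non-arithmetic lattice for which an exponent below $1/3$ has been established. Bernstein and Reznikov point out that their method would give only $1/4$ even under the Lindel\"of hypothesis for the Rankin--Selberg series.

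A companion problem is the growth of $L(s,f)=\sum_{n\geq1}\lambda_f(n)n^{-s}$ on the line $s=1/2+it$. Convexity gives the exponent $1/2$, and the Lindel\"of hypothesis predicts $0$. For the modular group, Good \cite{G2} proved the Weyl exponent $1/3$. This was recently lowered by a small amount in \cite{HMSS}.

We show that for typical lattices of large genus the exponent in the first problem is arbitrarily close to $0$, and the exponent in the second is at most $1/6+o(1)$.

\subsection{Discussion of Results}
Let $\tcal_{g,r}$ be the Teichm\"uller space of hyperbolic surfaces of genus $g$ with $r\geq1$ cusps, and assume that its real dimension $D=6g-6+2r$ is positive. We regard its points as marked torsion-free lattices. ``Almost every'' refers to the Lebesgue measure class, which contains the Weil--Petersson volume. Our only geometric hypothesis concerns the following quantity.

\begin{defn}\label{margulis}
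The \emph{Margulis constant} $\mar(\Gamma)$ is the infimum of
$$\max\{\dist(z,\gamma z),\dist(z,\gamma' z)\}$$
over all $z\in\HH$ and all non-commuting $\gamma,\gamma'\in\Gamma$.
\end{defn}

A lower bound on $\mar(\Gamma)$ allows both cusps and short closed geodesics. It is a version of the tangle-free condition of Monk and Thomas \cite{MT}. The function $\mar$ is continuous on $\tcal_{g,r}$, since nearby points are related by equivariant bi-Lipschitz maps with constants close to $1$ \cite{DE}.

\begin{theo}\label{ramanujan}
There are absolute constants $C_0,R_0$ with the following property. Let $R\geq R_0$ and $\theta=C_0R^{-1}\log R$. Then for almost every $\Gamma\in\tcal_{g,r}$ with $\mar(\Gamma)\geq R$, the coefficients of every form $f$ for $\Gamma$, at every cusp, satisfy
$$|\lambda_f(n)|\leq C_{f}\,|n|^{\theta},\qquad n\neq0.$$
\end{theo}

For fixed $r$, the Weil--Petersson probability that $\mar(\Gamma)\geq\frac14\log g$ tends to $1$ as $g\to\infty$. A random surface therefore has exponent $O(\log\log g/\log g)$; see Theorem \ref{random}.

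We obtain Theorem \ref{ramanujan} from an estimate for the correlation of $\lambda_f$ with any sequence chosen in advance.

\begin{theo}\label{general}
Let $R$ and $\theta$ be as above, and let $B_j(x)=\sum_{n\neq 0}b_j(n)e(nx)$, $j\geq1$, be any sequence of nonzero trigonometric polynomials. Then for almost every $\Gamma\in\tcal_{g,r}$ with $\mar(\Gamma)\geq R$, every form $f$ and every cusp, there is a constant $C$ such that
$$\sup_{\xi\in\R}\Big|\sum_{n\neq0}b_j(n)\lambda_f(n)e(n\xi)\Big|\leq C\,(j+\deg B_j)^{\theta}\,\|B_j\|_{L^\infty}\quad\text{for all } j\geq 1.$$
\end{theo}

Theorem \ref{ramanujan} consists of the two cases $B_j(x)=e(\pm jx)$. Taking partial sums of the Lerch zeta function instead gives a bound for $L$-functions. Translate the coordinate at the cusp so that $0$ is also a cusp of $\Gamma$. If $f$ is a holomorphic cusp form, $L(s,f)$ is then entire and satisfies Hecke's functional equation.

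\begin{theo}\label{Lfunction}
Let $R$ and $\theta$ be as above. For almost every $\Gamma\in\tcal_{g,r}$ with $\mar(\Gamma)\geq R$, and every holomorphic cusp form $f$ for $\Gamma$,
$$|L(\tfrac12+it,f)|\leq C_f\,(1+|t|)^{\frac16+3\theta},\qquad t\in\R.$$
\end{theo}

The coefficient $\lambda_f(n)$ is essentially $n^{-1/2}$ times a sum of about $n$ terms $e(-nx)$, where $x$ runs over parabolic fixed points of $\Gamma$. These points move when $\Gamma$ is deformed, and we estimate a high moment of the sum over Teichm\"uller space. The gradient of each phase in that moment is represented by a meromorphic quadratic differential. Where the surface is thick, a nonzero residue of this differential forces the gradient to be large. This yields square-root cancellation at one scale, with a loss that is small enough to be iterated. In the thin part the local group is cyclic, and there are so few terms that the triangle inequality suffices.

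Several ingredients have precedents. Integration by parts in deformation parameters, under a transversality condition, is used in \cite{PS} for fractal measures and in \cite{ET} for pointwise values of eigenfunctions. Iterating a one-scale $\Lambda(p)$ inequality to obtain decoupling in the sense of \cite{BD} is the method of {\L}aba and Wang \cite{LW} for Cantor sets; see also \cite{CD}. Lemma \ref{transversal} amounts to a lower bound for Poincar\'e's theta operator, whose dependence on the geometry of the surface was studied by McMullen \cite{Mc}.

Section \ref{motivation} treats a model sum. Section \ref{deformations} collects what we need about quasiconformal deformations and proves the gradient bound. Theorem \ref{general} is proved in Section \ref{proof} and Theorem \ref{Lfunction} in Section \ref{hecke}. In Section \ref{examples} we verify the hypothesis on $\mar(\Gamma)$ for deformations of congruence groups and for random surfaces.

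\begin{rem}
We do not prove the Ramanujan--Petersson bound for any fixed lattice, since $\theta$ tends to $0$ only as $R\to\infty$. The exceptional null set is not identified, and the theorems say nothing about an individual group such as a congruence subgroup. Generic lattices are expected to have few Maass cusp forms \cite{PhS}, so the main content concerns holomorphic forms and Eisenstein series.
\end{rem}

We write $X\lesssim Y$ if $X\leq CY$, and $X\asymp Y$ if $X\lesssim Y\lesssim X$. Constants may depend on $R$ and on the coordinate chart of $\tcal_{g,r}$, unless they are called absolute. They never depend on the large parameter $N$.

\section{Motivation: Expansions with variable digits}\label{motivation}

Let $K>p$ be positive integers. To each word $a\in\{1,\dots,K\}^J$ attach the moving point $x_a(u)=\sum_{j=1}^JK^{-j}u_{a_j}$, where $u\in[0,1]^K$. With $N=K^J$, consider the sum of $N$ terms
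$$S(u)=\sum_a e(Nx_a(u)).$$
Its $2p$-th moment counts the pairs of $p$-tuples of words for which the two sums of the linear forms $x_a$ agree. Since $p<K$, no carries occur in base $K$. The two tuples must therefore use the same letters, up to order, in each of the $J$ positions. There are at most $(p!\,K^p)^J$ such pairs, so
$$\|S\|_{L^{2p}}\leq (pK)^{J/2}=N^{\frac12+\frac{\log p}{2\log K}}.$$
Passing from this moment to an almost everywhere bound for polynomially many such sums costs a factor $N^{O(1/p)}$. Both losses are small if $p$ is about $\log K$.

For a Fuchsian group, the Margulis constant plays the part of $\log K$. The parameters $u_a$ are replaced by Beltrami coefficients supported in a large embedded disc. This accounts for the exponent $R^{-1}\log R$.

\section{Quasiconformal deformations and quadratic differentials}\label{deformations}

\subsection{Parabolic fixed points}
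Let $\Gamma_\infty$ be the group of integer translations. A \emph{scaling matrix} for a cusp $\cb$ is an element $\sigma_\cb\in PSL_2(\R)$ with $\sigma_\cb(\infty)=\cb$ that conjugates $\Gamma_\infty$ onto the stabilizer of $\cb$. We conjugate $\Gamma$ so that the cusp at which Fourier coefficients are taken is $\infty$, with the identity as scaling matrix. A different choice multiplies $\lambda_f(n)$ by some $e(n\xi)$, which does not affect Theorem \ref{general}.

An element $h\in\Gamma\sigma_\cb$ that does not fix $\infty$ can be written as
\begin{equation}\label{mobius}
h(z)=x_h-\frac{1}{c_h^2(z-x_h^*)},
\end{equation}
where $c_h>0$ is its lower left entry. Let $\dcal_\cb$ be the set of such $h$ with $x_h,x_h^*\in[0,1)$. These represent the double cosets in $\Gamma_\infty\backslash\Gamma\sigma_\cb/\Gamma_\infty$ that do not fix $\infty$.

By Shimizu's lemma \cite{Sh}, nonzero lower left entries in a discrete group containing $\Gamma_\infty$ have modulus at least $1$. Applying this to $h\Gamma_\infty h^{-1}\subset\Gamma$ and to $h^{-1}h'\in\sigma_\cb^{-1}\Gamma\sigma_\cb$ gives
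\begin{equation}\label{separation}
c_h\geq1,\qquad |x_h-x_{h'}|\geq\frac1{c_hc_{h'}}\quad\text{for distinct } h,h'\in\dcal_\cb.
\end{equation}

\subsection{Local coordinates on Teichm\"uller space}\label{charts}
The facts recalled here can be found in \cite{Ah,AB,IT}. Fix a lattice $\Gamma_0$, normalized as above, and a real basis $\mu_1,\dots,\mu_D$ of its harmonic Beltrami differentials. Extend them to $\CC$ by $\mu_j(\bar z)=\overline{\mu_j(z)}$. For $u\in\CC^D$ with $|u|<4\epsilon$, let $w_u$ be the quasiconformal map of $\CC$ that fixes $0$ and $1$ and has Beltrami coefficient $\sum u_j\mu_j$.

If $\epsilon$ is small, then $w_u(z)$ is holomorphic in $u$, is uniformly bounded for $z$ in compact sets, and satisfies $w_u(z+1)=w_u(z)+1$. For real $u$, the map $w_u$ preserves $\HH$ and $\R$, and
$$u\longmapsto\Gamma_u=w_u\Gamma_0w_u^{-1}$$
is a real-analytic chart of $\tcal_{g,r}$. After decreasing $\epsilon$, the Teichm\"uller and Euclidean distances are comparable on this chart. Two normalized maps define the same point of $\tcal_{g,r}$ exactly when they agree on $\R$.

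For a cusp $\cb$ of $\Gamma_0$, let $w_u^\cb$ be the normalized map with the same Beltrami coefficient as $w_u\circ\sigma_\cb$. It too is holomorphic in $u$ and commutes with $z\mapsto z+1$. For real $u$ and $h\in\Gamma_0\sigma_\cb$, put $h_u=w_u\circ h\circ(w_u^\cb)^{-1}\in PSL_2(\R)$. Then $(\sigma_\cb)_u$ is a scaling matrix for $\Gamma_u$, and $h\mapsto h_u$ identifies the sets $\dcal_\cb$ for $\Gamma_0$ and $\Gamma_u$. The data \eqref{mobius} of $h_u$ are
\begin{equation}\label{moving}
\begin{gathered}
x_h(u)=w_u(x_h),\qquad x_h^*(u)=w^\cb_u(x_h^*),\\
c_h(u)^{-2}=w_u(x_h)-w_u(x_h-c_h^{-2}).
\end{gathered}
\end{equation}
The last identity comes from evaluating $h_u$ at $x_h^*(u)+1$.

\begin{lem}\label{harnack}
Let $x,x'\in[-1,1]$ be distinct, and put $\Delta(u)=w_u(x)-w_u(x')$. Let $u_0$ be real with $|u_0|<\epsilon$, let $N$ be large, and let $U$ be the real ball of radius $1/\log N$ about $u_0$. The following estimates hold on $U$, uniformly in $x,x',u_0$.

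(i) If $|\Delta(u_0)|\leq\sigma$, where $N^{-1}\leq\sigma\leq1$, then $|\partial^\alpha\Delta|\lesssim_\alpha\sigma(\log N)^{|\alpha|}$.

(ii) If $|\Delta|\geq N^{-2}$ at some point of $U$, then $|\Delta|\asymp|\Delta(u_0)|$, and $|\partial^\alpha\log|\Delta||\lesssim_\alpha\log N$ for $\alpha\neq0$.
\end{lem}

\begin{proof}
On the complex ball $|u|<4\epsilon$, the function $\Delta$ is holomorphic, bounded and nowhere zero. For a suitable constant $C_1$, the function $G=\log(C_1/\Delta)$ is thus holomorphic with $\Re G\geq1$. The Schwarz lemma on complex lines gives
$$|G(u)-G(u_1)|\lesssim|u-u_1|\,\Re G(u_1)\qquad\text{for } |u_1|<2\epsilon,\ |u-u_1|\leq\epsilon.$$
For (i), take $u_1=u_0$. On the complex ball of radius $2/\log N$ we get $\Re G\geq(1-C/\log N)\log(C_1/\sigma)$, and hence $|\Delta|\lesssim\sigma$. Now use Cauchy's estimates. For (ii), take $u_1$ to be the given point. Then $\Re G(u_1)\lesssim\log N$, so $G-G(u_1)$ is $O(1)$ on $U$ and $O(\log N)$ for $|u-u_1|\leq\epsilon$. Cauchy's estimates again apply.
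\end{proof}

\subsection{A gradient bound in the thick part}
Let $\ell$ be an integer larger than a suitable absolute constant. Fix a real $u_0$ with $|u_0|<\epsilon$. For $x\in[0,1)$ write
$$x(u)=w_u(w_{u_0}^{-1}(x)),$$
so that $x(u_0)=x$. To a half-open dyadic interval $I\subset[0,1)$ with midpoint $x_I$ we attach the point $z_I=x_I+i|I|\in\HH$. We call $I$ \emph{thick} if
$$\dist(z_I,\gamma z_I)>10\ell\quad\text{for all }\gamma\in\Gamma_{u_0}\setminus\{1\},$$
and \emph{thin} otherwise. We shall use the identity
\begin{equation}\label{displacement}
\sinh\frac{\dist(z,\gamma z)}{2}=\frac{|cz^2+(d-a)z-b|}{2\Im z},\qquad\gamma=\begin{pmatrix}a&b\\c&d\end{pmatrix}.
\end{equation}

\begin{lem}\label{transversal}
Let $I$ be thick, of length $\sigma$, and let $x_1,\dots,x_{2\ell}\in I$. Let $e_1,\dots,e_{2\ell}\in[-2,2]$ have sum zero. Suppose that there is a dyadic interval $J\subset I$ of length $2^{-\ell}\sigma$ with $|\sum_{x_j\in J}e_j|\geq1/2$, and that the two adjacent intervals of the same length contain no $x_j$. Then $\Phi(u)=\sum_je_jx_j(u)$ satisfies
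$$|\nabla\Phi(u_0)|+|\Phi(u_0)|\log(1/\sigma)\gtrsim\sigma.$$
\end{lem}

\begin{proof}
Put
$$Q(z)=\sum_je_j\,\pi\cot\pi(z-x_j).$$
This function is $1$-periodic and satisfies $Q(\bar z)=\overline{Q(z)}$. It decays exponentially as $\Im z\to\pm\infty$, because $\sum e_j=0$. Consider the sets
\begin{align*}
S&=\{z\in\HH:|\Re z-x_I|\leq1/2\},\\
\kcal&=\{z:|z-x_I|\leq4^\ell\sigma,\ \Im z\geq4^{-\ell}\sigma\}.
\end{align*}
Thickness, applied to $z\mapsto z+1$, gives $2\sigma\sinh(5\ell)<1$. Hence $4^\ell\sigma<1/4$ and $\kcal\subset S$. For $z\in\kcal$ we have $\cosh\dist(z,z_I)\leq1+2\cdot4^{3\ell}$, so $\dist(z,z_I)\leq5\ell$. The translates of $\kcal$ under $\Gamma_{u_0}$ are therefore disjoint.

We first compare the mass of $|Q|$ on $\kcal$ with its mass on $S\setminus\kcal$. Plane integrals are taken with respect to Euclidean area, and the constants in this comparison are absolute. Take the circles about $x_J$ with radii strictly between $|J|/2$ and $3|J|/2$. By the residue theorem, the arc length integral of $|Q|$ over each of them is at least $\pi$. Thus
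\begin{equation}\label{masslower}
\int_S|Q|\geq\frac\pi2\,2^{-\ell}\sigma.
\end{equation}
For $z\in S$ with $|z-x_I|\geq4^\ell\sigma$, Taylor's formula gives
$$|Q(z)|\leq\frac{\pi^2|\Phi(u_0)|}{|\sin\pi(z-x_I)|^2}+\frac{C\ell\sigma^2}{|z-x_I|^3}.$$
This region contributes at most $C|\Phi(u_0)|\log(1/\sigma)+C\ell4^{-\ell}\sigma$. The rest of $S\setminus\kcal$ lies in a rectangle of width $2\cdot4^\ell\sigma$ and height $4^{-\ell}\sigma$. There $|Q|\leq C\sum_j|z-x_j|^{-1}$, and each summand has integral at most $C\ell4^{-\ell}\sigma$. Combining these bounds with \eqref{masslower}, we find for large $\ell$ that
\begin{equation}\label{massgap}
\int_{\kcal}|Q|-\int_{S\setminus\kcal}|Q|\geq2^{-\ell}\sigma-C|\Phi(u_0)|\log(1/\sigma).
\end{equation}

Let $\mu$ be the $\Gamma_{u_0}$-invariant Beltrami coefficient on $\HH$ that equals $\overline Q/|Q|$ on $\kcal$ and vanishes off the translates of $\kcal$. Extend it to $\CC$ by reflection. Since $|\mu|\leq1$, the number $\Re\int_S\mu Q$ is at least the left side of \eqref{massgap}.

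For small real $\delta$, let $w^{\delta\mu}$ be the normalized quasiconformal map with coefficient $\delta\mu$. The maps $w^{\delta\mu}\circ w_{u_0}$ define a smooth curve $u(\delta)$ in our chart. It has Teichm\"uller speed at most $1$ at $\delta=0$, so $|u'(0)|\lesssim1$. Moreover $x(u(\delta))=w^{\delta\mu}(x)$.

The derivative $\dot w=\partial_\delta w^{\delta\mu}|_{\delta=0}$ is continuous and $1$-periodic, has polynomial growth, and solves $\bar\partial\dot w=\mu$ \cite[Chapter V]{Ah}. On $\CC/\Z$, the distribution $\bar\partial Q$ consists of the point masses $\pi e_j$ at $x_j$. Stokes' formula gives
$$2\Re\int_S\mu Q=\int_{\CC/\Z}\mu Q=-\pi\sum_je_j\dot w(x_j)=-\pi\,\nabla\Phi(u_0)\cdot u'(0).$$
The lemma now follows from \eqref{massgap}.
\end{proof}

\section{Proof of Theorem \ref{general}}\label{proof}

Throughout this section
$$\ell=\lfloor R/13\rfloor,\qquad\eta=\frac1\ell,\qquad\kappa=\frac{2\log_2\ell}{\ell}.$$
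We prove the theorem with the exponent $\kappa+11\eta$, which is at most $C_0R^{-1}\log R$. Countably many balls $|u|<\epsilon$ from \S\ref{charts} cover $\tcal_{g,r}$, and there are finitely many cusps. It is therefore enough to treat the cusp $\infty$ and the set
$$E=\{u\in\R^D:|u|<\epsilon,\ \mar(\Gamma_u)\geq R\}.$$
For a large integer $N$, put $\ncal=\Z\cap[N,(1+\eta/4)N]$ and $\rho=(\log N)^{-3}$.

\subsection{Moment bounds for sums over moving points}
Fix $u_0\in E$. Choose smooth cutoffs $\chi_1,\chi_2\geq0$. The first has compact support in $(1/2,2)$ and equals $1$ on $[3/4,5/4]$. The second has compact support in the ball of radius $2$ in $\R^D$ and equals $1$ on the unit ball. Let $\|\cdot\|$ be the $L^{2\ell}$ norm for the measure
$$d\omega=\chi_1(t)\,\rho^{-D}\chi_2\Big(\frac{u-u_0}{\rho}\Big)\,dt\,d\xi\,du,\qquad \xi\in\R/\Z.$$

\begin{prop}\label{keyprop}
Let $1\leq M\leq N^{1+2\eta}$ and $\Omega=N^{1+3\eta}/M$. Let $P\subset[0,1)$ be a set whose points are at least $1/M$ apart. For $x\in P$ let
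$$f_x(t,\xi,u)=\sum_{n\in\ncal}a_{x,n}(t,u)\,e\big(n(\xi-t\,x(u))\big).$$
Suppose that $|f_x|\leq A_0$ and $|\partial_{t,u}^\alpha a_{x,n}|\leq A_{|\alpha|}\Omega^{|\alpha|}$ for all $\alpha$, on the support of $\omega$. Then
$$\Big\|\sum_{x\in P}f_x\Big\|\lesssim N^{4\eta}M^{\frac12+\kappa}$$
for all large $N$. The implied constant and the threshold for $N$ depend only on $\ell$, the chart and the constants $A_0,A_1,\dots$.
\end{prop}

\begin{proof}
Write $F_I=\sum_{x\in P\cap I}f_x$. Let $\sigma_0$ be the power of $2$ in $[N^{4\eta}/M,2N^{4\eta}/M)$, and call the dyadic intervals of length $\sigma_0$ \emph{leaves}. A leaf contains $O(N^{4\eta})$ points of $P$. Hence $\|F_I\|\leq K_0$ for all leaves, where $1\leq K_0\lesssim N^{4\eta}$.

\medskip
\noindent\emph{Step 1: decoupling at one scale.} Let $I$ be thick, of length $\sigma\geq2^\ell\sigma_0$. Let $\jcal$ be any collection of dyadic subintervals of $I$ of length $2^{-\ell}\sigma$. We claim that
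\begin{equation}\label{decoupling}
\Big\|\sum_{J\in\jcal}F_J\Big\|\leq\sqrt{2\ell}\,\Big(\sum_{J\in\jcal}\|F_J\|^2\Big)^{1/2}+2.
\end{equation}
Split $\jcal$ into two classes, neither of which contains adjacent intervals. It suffices to prove, for each class, that
\begin{equation}\label{oneclass}
\int\Big|\sum_JF_J\Big|^{2\ell}d\omega\leq\ell!\,\Big(\sum_J\|F_J\|^2\Big)^\ell+1.
\end{equation}

Expand the integrand into products $F_{J_1}\cdots F_{J_\ell}\overline{F_{J_{\ell+1}}\cdots F_{J_{2\ell}}}$. Consider first the products in which the last $\ell$ intervals are a permutation of the first $\ell$. Their sum is at most $\ell!\,(\sum_J|F_J|^2)^\ell$. By Minkowski's inequality in $L^\ell(\omega)$, its integral is at most the first term on the right of \eqref{oneclass}.

Expand the remaining products further, over the points $x_j\in P\cap J_j$ and the frequencies $n_j\in\ncal$. This gives at most $N^{6\ell}$ terms, and we show that each has integral $O_A(N^{-A})$ for every $A$. Put $e_j=n_j/N$ for $j\leq\ell$ and $e_j=-n_j/N$ for $j>\ell$. The integral in $\xi$ vanishes unless $\sum e_j=0$. In that case we are left with
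\begin{equation}\label{oscillatory}
\int a(t,u)\,e(-Nt\,\Phi(u))\,d\omega,\qquad\Phi(u)=\sum_je_jx_j(u),
\end{equation}
where $|\partial^\alpha a|\lesssim_\alpha\Omega^{|\alpha|}$.

Some interval $J$ occurs a different number of times in the two halves of the product. Since $1\leq|e_j|\leq1+1/(4\ell)$, it follows that $|\sum_{x_j\in J}e_j|\geq1/2$. So Lemma \ref{transversal} applies. Also $\Phi=\sum e_j(x_j(u)-x_1(u))$ and $\sigma\geq N^{-1}$, so Lemma \ref{harnack}(i) gives $|\partial^\alpha\Phi|\lesssim_\alpha\sigma(\log N)^{|\alpha|}$. On the support of $\omega$, therefore, $\Phi$ varies by $O(\sigma/\log^2N)$ and $\nabla\Phi$ varies by $O(\sigma/\log N)$. Consequently one of the following holds on the whole support:
\begin{itemize}
\item $|\Phi|\gtrsim\sigma/\log N$;
\item $|v\cdot\nabla\Phi|\gtrsim\sigma$ for a fixed unit vector $v$.
\end{itemize}
Integrate by parts in \eqref{oscillatory}, using $t$ in the first case and the direction $v$ in the second. Since $\Omega\geq N^\eta$ exceeds both $\rho^{-1}$ and $(\log N)^2$, each integration gains a factor
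$$O\Big(\frac{\Omega\log N}{N\sigma}\Big)=O(N^{-\eta}\log N).$$
This proves \eqref{oneclass} and hence \eqref{decoupling}.

\medskip
\noindent\emph{Step 2: counting thin intervals.} Keep the same $I$, and say that its dyadic subintervals of length $2^{-j}\sigma$ have generation $j$. For $j\geq\ell$, let $\jcal_j$ consist of the thin intervals of generation $j$ whose ancestors of generations $\ell,\dots,j-1$ are also thin. We claim that
\begin{equation}\label{thincount}
\#\jcal_j\leq18\cdot2^{j/2}.
\end{equation}

If $J$ has generation $\ell$, then $\dist(z_I,z_J)\leq\frac12+\ell\log2\leq\ell$. An element of $\Gamma_{u_0}$ that moves $z_J$ by at most $10\ell$ thus moves $z_I$ by at most $12\ell<R$. By Definition \ref{margulis}, all such elements commute, as $J$ ranges over generation $\ell$. Centralizers of nontrivial elements in a torsion-free Fuchsian group are cyclic, so these elements lie in one maximal cyclic subgroup $\langle\gamma\rangle$.

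By \eqref{displacement}, $\gamma$ moves no point further than any of its nontrivial powers does. Hence
\begin{equation}\label{samegenerator}
\dist(z_J,\gamma z_J)\leq10\ell
\end{equation}
for $J\in\jcal_\ell$. The points attached to an interval and to one of its halves are less than $1$ apart. The same commutation argument therefore extends \eqref{samegenerator} to every $J\in\jcal_j$, by induction on $j$.

Let $p(z)$ be the polynomial of degree at most two in \eqref{displacement}. Since $I$ is thick, \eqref{samegenerator} gives $|p(z_J)|<2^{-j}|p(z_I)|$. Some root $\zeta$ of $p$ then satisfies
$$|z_J-\zeta|\leq2^{-j/2}|z_I-\zeta|\leq2^{-j/2}\big(2\sigma+|z_J-\zeta|\big).$$
So $|z_J-\zeta|\leq4\cdot2^{-j/2}\sigma$. Each root accounts for at most $8\cdot2^{j/2}+1$ intervals, and \eqref{thincount} follows.

\medskip
\noindent\emph{Step 3: induction on scales.} We show by induction on $|I|$ that
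\begin{equation}\label{induction}
\|F_I\|\leq2^\ell K_0\,(|I|/\sigma_0)^{\frac12+\kappa}
\end{equation}
whenever $|I|\geq\sigma_0$ and $I$ is thick or a leaf. If $|I|<2^\ell\sigma_0$, this follows from the triangle inequality.

Otherwise, apply \eqref{decoupling} to the thick subintervals of generation $\ell$. Bisect the thin ones repeatedly, stopping at a thick interval or a leaf. By \eqref{thincount}, this produces at most $36\cdot2^{j/2}$ pieces of generation $j$, for each $j\geq\ell$. We add these pieces by the triangle inequality and use the inductive hypothesis on every term. The ratio of $\|F_I\|$ to the right side of \eqref{induction} is then at most
$$\sqrt{2\ell}\;2^{-\kappa\ell}+2^{1-\ell}+36\sum_{j\geq\ell}2^{-\kappa j}.$$
As $2^{-\kappa\ell}=\ell^{-2}$, this is $O(1/\ell)$ with an absolute constant. It is at most $1$ when $R_0$ is large, and \eqref{induction} follows.

It remains to start the decomposition. Let $\sigma_1\leq1$ be the largest power of $2$ such that $z\mapsto z+1$ moves points of height $\sigma_1$ by more than $10\ell$. It moves them by at most $10\ell+2<R$. Any element that moves such a point by at most $10\ell$ must therefore commute with $z\mapsto z+1$. It then lies in $\Gamma_\infty$, and so is trivial. Thus all dyadic intervals of length $\sigma_1$ are thick, and their number depends only on $\ell$.

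If $\sigma_0\leq\sigma_1$, sum \eqref{induction} over these intervals and use $\sigma_0^{-1}\leq M$. If $\sigma_0>\sigma_1$, then $\#P\lesssim N^{4\eta}$ and the proposition is immediate.
\end{proof}

\subsection{Poincar\'e series on a closed horocycle}
Fix an even integer $k$, an integer $Y\geq1$ and a cusp $\cb$. Constants may now also depend on $k$ and $Y$. For $h\in PSL_2(\R)$ with bottom row $(c,d)$, write
$$(\phi|h)(z)=\Big(\frac{cz+d}{|cz+d|}\Big)^{-k}\phi(hz).$$
Choose $V\in C_0^\infty((1/4,4))$ equal to $1$ on $[1/2,2]$. For $m,\nu\in\Z$ and $H\in2^\Z$, put
$$\phi_{m,\nu,H}(z)=(\Im z)^{\frac12+i\nu}\,V(\Im z/H)\,e(m\Re z).$$
Let $y=Y/N$ and $B(x)=\sum_{n\in\ncal}b(n)e(nx)$. For $H\geq N^{-\eta}$, define
\begin{equation}\label{Tdef}
T(t,\xi,u)=\sum_{h\in\dcal_\cb}\int_\R(\phi_{m,\nu,H}|h_u^{-1})(x+iy)\,B(\xi-tx)\,dx.
\end{equation}

\begin{lem}\label{poincare}
Let $N$ be large. Then $|T|\lesssim N^2\|B\|_\infty$ for all real $t,\xi$, and $T=0$ if $H>4N$. Suppose in addition that
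\begin{equation}\label{mainrange}
|m|,|\nu|\leq N^\eta,\qquad\text{and that either } m=0\text{ or }H\leq N^\eta.
\end{equation}
Then
$$\int_E\sup_\xi|T(1,\xi,u)|^{2\ell}\,du\lesssim N^2\big(N^{-\frac12+\kappa+5\eta}\|B\|_\infty\big)^{2\ell}.$$
\end{lem}

\begin{proof}
In the term of \eqref{Tdef} indexed by $h$, substitute $x=x_h(u)+yv$ and put $\tau=c_h(u)^2y$. By \eqref{mobius},
$$h_u^{-1}(x+iy)=x_h^*(u)-vy'+iy',\qquad y'=\frac{1}{\tau(1+v^2)}.$$
This term is therefore $f_h=\sum_{n\in\ncal}a_{h,n}(t,u)\,e(n(\xi-tx_h(u)))$, where
\begin{multline*}
a_{h,n}(t,u)=y\,b(n)\,e(mx_h^*(u))\\
\times\int_\R\Big(\frac{v+i}{|v+i|}\Big)^{-k}(y')^{\frac12+i\nu}\,V(y'/H)\,e(-mvy'-ntyv)\,dv.
\end{multline*}
On the support of the integrand, $y'\asymp H$ and $1+v^2\leq4/(\tau H)$. So $f_h$ vanishes unless $H\leq4N$ and $c_h(u)^2\leq4N^{1+\eta}$. Taking absolute values in \eqref{Tdef} and in the last formula, and using $|b(n)|\leq\|B\|_\infty$, we get
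\begin{equation}\label{size}
|f_h|+|a_{h,n}|\lesssim y\,\tau^{-1/2}\|B\|_\infty\lesssim\frac{\|B\|_\infty}{N^{1/2}c_h(u)}.
\end{equation}
By \eqref{separation} there are $O(N^{1+\eta})$ nonzero terms. This proves the first two assertions.

Now assume \eqref{mainrange} and fix $u_0\in E$. Discard those $h$ for which $f_h$ vanishes identically when $|u-u_0|\leq2\rho$. For the others, \eqref{moving} and Lemma \ref{harnack}(ii) show that on this ball $c_h(u)\asymp c_h(u_0)$, and that all derivatives of $\log\tau$ are $O(\log N)$. Group these $h$ according to
$$M/2<c_h(u_0)^2\leq M,$$
where $M$ is a power of $2$ and $1\leq M\lesssim N^{1+\eta}$. In each group the points $x_h(u_0)$ are at least $1/M$ apart, by \eqref{separation}, and $\tau\asymp M/N\lesssim N^\eta$.

In the integral defining $a_{h,n}$, each derivative $\partial_t$ costs a factor $O((\tau H)^{-1/2})$. Each derivative $\tau\partial_\tau$ costs $O(1+|\nu|+|m|(H/\tau)^{1/2})$. Under \eqref{mainrange}, both factors are
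$$O(N^{3\eta/2}\tau^{-1/2})=O(N^{1+2\eta}/M).$$
The derivatives of $x_h^*(u)$ are bounded, by \eqref{moving} and Cauchy's estimates. Hence
$$|\partial_{t,u}^\alpha a_{h,n}|\lesssim_\alpha(NM)^{-1/2}\|B\|_\infty\,(N^{1+3\eta}/M)^{|\alpha|}.$$
By this and \eqref{size}, Proposition \ref{keyprop} applies to each group after division by $(NM)^{-1/2}\|B\|_\infty$. Summing over $M$ gives
\begin{equation}\label{localmoment}
\|T\|\lesssim\sum_MN^{-\frac12+4\eta}M^\kappa\|B\|_\infty\lesssim N^{-\frac12+\kappa+5\eta}\|B\|_\infty.
\end{equation}

We next remove the averages in $t$ and $\xi$. The integrands in \eqref{Tdef} are supported where $|x-x_h(u)|\leq2(y/H)^{1/2}\leq1$. For fixed $u$, the function $T$ is thus bounded and has Fourier transform in $(t,\xi)$ supported in a ball of radius $O(N)$. It equals its convolution with $N^2\Psi(Nt,N\xi)$ for a fixed Schwartz function $\Psi$. H\"older's inequality and periodicity in $\xi$ give
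$$\sup_\xi|T(1,\xi,u)|^{2\ell}\lesssim_AN^2\int_\R\int_0^1\frac{|T(t,\xi,u)|^{2\ell}}{(1+N|t-1|)^{A}}\,d\xi\,dt.$$
The range $|t-1|>1/4$ is negligible, because $|T|\lesssim N^2\|B\|_\infty$. Finally, cover $E$ by $O(\rho^{-D})$ balls of radius $\rho$ with centres $u_0\in E$, and apply \eqref{localmoment} on each.
\end{proof}

\subsection{Passage to all forms}
We first choose the null set. For $N'\in\ncal$ put
$$B_{j,N,N'}(x)=\sum_{N\leq n\leq N'}b_j(n)e(nx).$$
The $L^1$ bound for the Dirichlet kernel gives $\|B_{j,N,N'}\|_\infty\lesssim\|B_j\|_\infty\log N$. Take $B=B_{j,N,N'}$ in \eqref{Tdef}. For given $j$ and $N$, there are $O(N^2)$ choices of $(N',\cb,m,\nu,H)$ that satisfy \eqref{mainrange} and $N^{-\eta}\leq H\leq4N$. Sum over these choices, over $j$, and over all large $N$. Since $\ell\eta=1$, Lemma \ref{poincare} yields
$$\sum\int_E\bigg(\frac{N^{1/2}\sup_\xi|T(1,\xi,u)|}{(j+N)^{\kappa+10\eta}\|B_j\|_\infty}\bigg)^{2\ell}du\lesssim\sum_{j,N}\frac{N^4}{(j+N)^8}<\infty.$$
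For almost every $u\in E$, it follows that
\begin{equation}\label{aebound}
\sup_\xi|T(1,\xi,u)|\leq C(u,k,Y)\,N^{-\frac12}(j+N)^{\kappa+10\eta}\|B_j\|_\infty
\end{equation}
for all these choices at once. There are countably many pairs $(k,Y)$, so one null set serves for all of them.

Fix $u$ outside this set and let $f$ be a form for $\Gamma=\Gamma_u$. From now on constants may depend on $u$ and $f$, and the scaling matrices are those of \S\ref{charts}. If $f$ is holomorphic, put $F=(\Im z)^{k/2}f$. Otherwise put $F=f$ and $k=0$. Then $F|\gamma=F$ for $\gamma\in\Gamma$, and for $n>0$
\begin{equation}\label{whittaker}
\int_0^1F(x+iy)e(-nx)\,dx=\lambda_f(n)\,n^{-1/2}\,W(ny).
\end{equation}
Here $W(v)$ is $v^{k/2}e^{-2\pi v}$ or $v^{1/2}K_{s-1/2}(2\pi v)$, respectively. In either case $W(v)\neq0$ for large $v$. Choose $Y$ so that $W$ has no zero in $[Y,2Y]$.

We write $F$ as a sum of Poincar\'e series. Let $\psi\geq0$ be smooth, equal to $0$ on $(0,y_0]$ and to $1$ on $[2y_0,\infty)$. The locally finite sum
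$$Z(z)=\sum_\cb\ \sum_{h\in\Gamma\sigma_\cb/\Gamma_\infty}\psi(\Im h^{-1}z),$$
taken over inequivalent cusps, is $\Gamma$-invariant. It is everywhere positive if $y_0$ is small, and it equals $1$ high in each cusp. With $\phi_\cb=\psi(\Im z)\cdot\big((F/Z)|\sigma_\cb\big)$, we have
\begin{equation}\label{partition}
F=\sum_\cb\ \sum_{h\in\Gamma\sigma_\cb/\Gamma_\infty}\phi_\cb|h^{-1}.
\end{equation}

The function $\phi_\cb$ is smooth and $1$-periodic. For large $\Im z$, its constant term is a combination of powers of $\Im z$ with exponents of real part at most $1/2$. The rest of $\phi_\cb$ decays exponentially, as do its derivatives. Cut $(\Im z)^{-1/2}\phi_\cb$ into pieces supported in $H/2\leq\Im z\leq2H$ by a smooth dyadic partition of unity. Expand each piece in a Fourier series of period $1$ in $\Re z$ and period $2\pi$ in $\log\Im z$, and multiply by $V(\Im z/H)$. Since $\log16<2\pi$, this gives
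\begin{equation}\label{expansion}
\phi_\cb=\sum_{H\geq y_0/2}\ \sum_{m,\nu}\beta^\cb_{m,\nu,H}\,\phi_{m,\nu,H}.
\end{equation}
For every $A$ we have $|\beta^\cb_{m,\nu,H}|\lesssim_A(1+|m|+|\nu|)^{-A}$, with an extra factor $(1+H)^{-A}$ when $m\neq0$.

Let $N$ be so large that $y=Y/N<y_0$ and $N^{-\eta}\leq y_0/2$. The coset in \eqref{partition} that fixes $\infty$ then contributes nothing at height $y$. Unfold the other cosets and insert \eqref{expansion}. With $T$ formed from the corresponding indices, we obtain
$$\int_0^1F(x+iy)B_{j,N,N'}(\xi-x)\,dx=\sum_{\cb,m,\nu,H}\beta^\cb_{m,\nu,H}\,T(1,\xi,u).$$
Only $O(\log N)$ values of $H$ contribute. The terms that violate \eqref{mainrange} add up to $O(N^{-1}\|B_j\|_\infty)$, by the decay of the $\beta^\cb_{m,\nu,H}$ and the first bound in Lemma \ref{poincare}. To the other terms we apply \eqref{aebound}. By \eqref{whittaker},
\begin{multline*}
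\Big|\sum_{N\leq n\leq N'}b_j(n)\lambda_f(n)\,n^{-1/2}W(nY/N)\,e(n\xi)\Big|\\
\lesssim N^{-\frac12}(\log N)(j+N)^{\kappa+10\eta}\|B_j\|_\infty.
\end{multline*}

On $\ncal$, the weight $n^{1/2}/W(nY/N)$ has supremum and total variation $O(N^{1/2})$. Partial summation gives
$$\sup_\xi\Big|\sum_{n\in\ncal}b_j(n)\lambda_f(n)e(n\xi)\Big|\lesssim(\log N)(j+N)^{\kappa+10\eta}\|B_j\|_\infty.$$
Apart from a bounded initial segment, which contributes $O(\|B_j\|_\infty)$, the integers $1\leq n\leq\deg B_j$ are covered by $O(\log(2\deg B_j))$ disjoint blocks $\ncal$. Summing over the blocks proves the required bound for the positive frequencies, with exponent $\kappa+11\eta$. Negative frequencies occur only in weight zero, and for these we apply the same result to $\overline f$ and the sequence $\overline{B_j}$. Theorem \ref{general} follows. \qed

\section{The case of Hecke $L$-functions}\label{hecke}

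We now prove Theorem \ref{Lfunction}. For integers $t_0$ and $N$ with $|t_0|\geq2$ and $1\leq N\leq|t_0|^{4/3}$, put
$$B_{t_0,N}(x)=\sum_{n\leq N}n^{-\frac12-it_0}e(nx).$$
Van der Corput's second and third derivative tests \cite[Theorems 5.9 and 5.11]{Ti} are not affected by a linear term in the phase. They show that the sum of $n^{-it_0}e(nx)$ over any subinterval of $[M,2M]$ is
$$\lesssim\min\big\{|t_0|^{1/2}+M|t_0|^{-1/2},\ M^{1/2}|t_0|^{1/6}+M|t_0|^{-1/6}\big\}.$$
We use the second bound for $M\leq|t_0|^{2/3}$ and the first for $|t_0|^{2/3}\leq M\leq|t_0|^{4/3}$. In both ranges the result is $O(M^{1/2}|t_0|^{1/6})$. Hence $\|B_{t_0,N}\|_\infty\lesssim|t_0|^{1/6}\log|t_0|$.

List these polynomials in order of increasing $|t_0|$. The index of $B_{t_0,N}$ is then $O(|t_0|^{7/3})$. By Theorem \ref{general}, for almost every $\Gamma$ with $\mar(\Gamma)\geq R$,
\begin{equation}\label{partialsums}
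\Big|\sum_{n\leq N}\lambda_f(n)n^{-\frac12-it_0}\Big|\lesssim_f|t_0|^{\frac16+\frac{7\theta}3}\log|t_0|.
\end{equation}
This holds for every form, every cusp and every choice of scaling matrix.

Let $f$ be a holomorphic cusp form. Let $\lambda_f^*(n)$ be its coefficients at the cusp $0$, taken with an antidiagonal scaling matrix. Hecke's functional equation relates $L(s,f)$ to $\sum\lambda_f^*(n)n^{s-1}$, with the usual gamma factor of weight $k$. It implies, for $|t|\geq3$, the approximate functional equation
$$L(\tfrac12+it,f)=\sum_{n\geq1}\frac{\lambda_f(n)}{n^{1/2+it}}V_t(n)+\epsilon_t\sum_{n\geq1}\frac{\lambda_f^*(n)}{n^{1/2-it}}V_{-t}(n),$$
where $|\epsilon_t|=1$ and $|V_t(v)|+|vV_t'(v)|\lesssim_A(1+v/|t|)^{-A}$ for every $A$. See \cite[Theorem 5.3 and Proposition 5.4]{IK}, whose proofs make no use of an Euler product.

Let $t_0$ be an integer nearest to $t$. The terms with $n>|t_0|^{4/3}$ are negligible. On the remaining range, the weight $v^{-i(t-t_0)}V_t(v)$ is bounded and has total variation $O(\log|t|)$. Partial summation and \eqref{partialsums} bound the first sum by
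$$O\big(|t|^{\frac16+\frac{7\theta}3}\log^2|t|\big)=O\big(|t|^{\frac16+3\theta}\big).$$
The second sum is handled in the same way, with $-t_0$ in place of $t_0$. \qed

\begin{rem}
The exponent $1/6$ enters only through $\|B_{t_0,N}\|_\infty$, a quantity attached to zeta functions of degree one.
\end{rem}

\section{Some Examples}\label{examples}

We describe two families with large Margulis constant. The first is a neighbourhood of a given arithmetic group, and the second fills most of moduli space.

\subsection{Deformations of principal congruence groups}
Let $q\geq3$, so that $\Gamma(q)$ is torsion-free. Take non-commuting $\gamma,\gamma'\in\Gamma(q)$, represented by matrices congruent to the identity modulo $q$. Then $\gamma\gamma'-\gamma'\gamma\equiv0\pmod{q^2}$, and so
$$\tr[\gamma,\gamma']-2=-\det(\gamma\gamma'-\gamma'\gamma)\equiv0\pmod{q^4}.$$
This integer is nonzero, because $\gamma$ and $\gamma'$ have no common fixed point.

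If both elements move some $z$ by at most $\delta$, their commutator moves $z$ by at most $4\delta$. Hence $q^4-2\leq|\tr[\gamma,\gamma']|\leq2\cosh2\delta$, which gives $\mar(\Gamma(q))>\log q$. The same inequality holds on a neighbourhood of $\Gamma(q)$ in its Teichm\"uller space. For large $q$, our theorems therefore apply to almost every small deformation of $\Gamma(q)$, with $\theta=O(\log\log q/\log q)$.

\subsection{Random surfaces}
Give the moduli space of surfaces of genus $g$ with $r$ cusps its Weil--Petersson probability measure.

\begin{theo}\label{random}
Fix $r\geq1$. With probability $1-O_r(g^{-1/2}\log^6g)$ as $g\to\infty$, the conclusions of Theorems \ref{ramanujan} and \ref{Lfunction} hold with
$$\theta=4C_0\,\frac{\log\log g}{\log g}.$$
\end{theo}

\begin{proof}
Put $R=\frac14\log g$. We must bound the probability that $\mar(\Gamma)<R$. The argument is the one used for closed surfaces in \cite{MT}.

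If $\mar(\Gamma)<R$, there are two geodesic loops with a common base point, of total length less than $2R$, whose classes do not commute. Their union is a finite graph. Choose a spanning tree. Some two of the remaining edges define non-commuting elements of the free group $\Gamma$, and these generate a free subgroup of rank two. A narrow neighbourhood of the tree and these two edges is therefore an incompressible pair of pants or one-holed torus. Its boundary has length less than $4R$.

Straighten the boundary. If two boundary curves become the same geodesic, the pair of pants closes up to a one-holed torus. In all cases we obtain a subsurface of Euler characteristic $-1$, bounded by cusps and by at most three distinct simple closed geodesics of total length less than $4R$.

Let $V_{g,r}(x)$ be the Weil--Petersson volume for boundary lengths $x$, and put $V_{g,r}=V_{g,r}(0)$. By Mirzakhani's integration formula \cite{M1}, the expected number of such subsurfaces of a given topological type is
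$$\lesssim\frac1{V_{g,r}}\int_{\sum x_j\leq4R}V_{\rm in}(x)\,V_{\rm out}(x)\prod_jx_j\,dx_j.$$
Here $V_{\rm in}$ is $1$ for a pair of pants and $O(1+x_1^2)$ for a torus. The factor $V_{\rm out}$ is the product of the volumes for the complementary components, whose signatures we denote by $(g_a,r_a)$. We have $V_{g',r'}(x)\leq e^{\sum x_j/2}V_{g',r'}$ by \cite{M2}. The expectation is therefore
$$\lesssim R^6e^{2R}\,V_{g,r}^{-1}\prod_aV_{g_a,r_a}.$$

Put $\chi=2g-2+r$ and $\chi_a=2g_a-2+r_a$. There are at most three complementary components, and they satisfy $\chi_a\geq1$, $\sum\chi_a=\chi-1$ and $r_a\leq r+3$. The numbers $\chi_a$ determine the topological type up to $O_r(1)$ choices. The asymptotic formula of Mirzakhani and Zograf \cite[Theorem 1.2]{MZ} gives, for $r'\leq r+3$,
$$V_{g',r'}\asymp_r v(2g'-2+r'),\qquad v(m)=(m-1)!\,(4\pi^2)^m\,m^{-1/2}.$$
If $m_1+m_2=m$ with $m_1,m_2\geq1$, then $(m_1-1)!\,(m_2-1)!\leq(m-2)!$ and $m_1m_2\geq m/2$. Hence $\sum_{m_1+m_2=m}v(m_1)v(m_2)\lesssim v(m)$. Summing over all types and using Markov's inequality, we bound the probability in question by
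$$C_r\,R^6e^{2R}\,\frac{v(\chi-1)}{v(\chi)}\lesssim_r\frac{\log^6g}{g^{1/2}}.\qedhere$$
\end{proof}

\end{document}
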